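\documentclass[11pt, oneside]{article}
\usepackage{geometry}
\usepackage{amssymb,amsmath,amsthm}
\title{Decay rates for the damped wave equation on compact symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Tb}{\mathbb{T}}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\nm}[1]{\left\| #1 \right\|}
\newcommand{\ip}[1]{\left\langle #1 \right\rangle}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Qc}{\mathcal{Q}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Pc}{\mathcal{P}}
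\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\maketitle

\begin{abstract}
On every compact Riemannian symmetric space, energy decay for the damped wave equation is shown to be governed by the maximal flats. A damping that is positive somewhere on each maximal flat gives polynomial decay. A damping that vanishes near one of them gives at best logarithmic decay. In the first case the rate improves with the regularity of the damping, up to $1/t^{1-\e}$, and it cannot be better than $1/t$ if the damping vanishes near the closure of a geodesic. The main step is a necessary and sufficient condition for observability of the Schr\"odinger equation on these spaces. The proof combines coherent states, an induction over resonant subspaces, and an exact finite propagation property of the Schr\"odinger group.
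\end{abstract}

\section{Introduction}
On a closed connected Riemannian manifold $M$, consider the damped wave equation
\[
\begin{cases}
\p_t^2 v-\Delta v+W\p_t v=0, & t>0,\\
(v,\p_t v)|_{t=0}=(v_0,v_1)\in H^2(M)\times H^1(M),
\end{cases}
\]
where $W\geq 0$ is bounded. Its energy is
\[
E(v,t)=\frac12\int_M|\nabla v|^2+|\p_t v|^2\,dx .
\]
For continuous $W$, the energy decays uniformly exactly when every geodesic enters $\{W>0\}$. If this geometric control condition fails, one looks for the smallest $r(t)$ such that all solutions satisfy
\begin{equation}\label{e:gen}
E(v,t)^{1/2}\leq r(t)\left(\nm{v_0}_{H^2}+\nm{v_1}_{H^1}\right),\end{equation}
and in particular for polynomial rates
\begin{equation}\label{e:poly}
E(v,t)^{1/2}\leq C(1+t)^{-\alpha}\left(\nm{v_0}_{H^2}+\nm{v_1}_{H^1}\right).
\end{equation}

The two classical examples behave in opposite ways. On a flat torus every nonzero continuous damping gives \eqref{e:poly}. On a round sphere, a damping that vanishes near a single great circle gives only logarithmic decay. Both are compact symmetric spaces, as are products of spheres and tori, Grassmannians, and compact connected Lie groups with bi-invariant metrics. This paper finds the condition that separates the two behaviors on all such spaces.

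From now on $M$ is a compact connected Riemannian symmetric space. A \emph{flat} means a complete, connected, totally geodesic flat submanifold of maximal dimension. The flats are mutually congruent tori, and their dimension is the rank of $M$. The result is easiest to state when the damping vanishes very gradually.

\begin{theorem}\label{t:simple}
Let $W\in C^1(M)$ be nonnegative and not identically zero. Suppose that $|\nabla W|\leq C_\e W^{1-\e}$ for every $\e\in(0,1)$.
\begin{enumerate}
\item If $\{W>0\}$ meets every flat, then \eqref{e:poly} holds for every $\alpha<1$.
\item If $W$ vanishes near the closure of some geodesic, then \eqref{e:poly} fails for every $\alpha>1$.
\item If $W$ vanishes near some flat, then the best rate in \eqref{e:gen} is comparable to $1/\log(2+t)$.
\end{enumerate}
\end{theorem}

This follows from a statement for general damping. Let $\omega$ be the union of the open sets on which $W$ has positive essential infimum.

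\begin{theorem}\label{t:main}
Let $W\geq0$ be bounded and measurable.
\begin{enumerate}
\item If $\omega$ meets every flat, then \eqref{e:poly} holds with $\alpha=1/2$.
\item If moreover there are $s,C_0>0$ such that
\begin{equation}\label{e:reg}
W(y)\leq C_0\left(W(x)+d(x,y)^s\right)\qquad\text{for all }x,y\in M,
\end{equation}
then \eqref{e:poly} holds for every $\alpha<\frac{s+2}{s+4}$.
\item If $W$ vanishes near the closure of some geodesic, then \eqref{e:gen} forces $r(t)\geq c/t$ for large $t$.
\item If $W$ vanishes near some flat, then \eqref{e:gen} forces $r(t)\geq c/\log t$ for large $t$.
\end{enumerate}
\end{theorem}

The geometric content of the first two parts is the following characterization.

\begin{theorem}\label{t:obs}
Let $a\geq0$ be continuous on $M$. The following are equivalent.
\begin{enumerate}
\item There is no flat on which $a$ vanishes identically.
\item For every $T>0$ there is $c>0$ such that
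\begin{equation}\label{e:obs}
\int_0^T\!\!\int_M a\,|e^{-it\Delta}u|^2\,dx\,dt\geq c\nm{u}_{L^2}^2\qquad\text{for all }u\in L^2(M).
\end{equation}
\item There is $c>0$ such that $\int_M a|u|^2\geq c\nm{u}_{L^2}^2$ for every eigenfunction $u$ of $\Delta$.
\end{enumerate}
\end{theorem}

\noindent\textbf{Remarks}
\begin{itemize}
\item If $|\nabla W|\leq CW^{1-\e}$ then $W^\e$ is Lipschitz, and \eqref{e:reg} holds with $s=1/\e$. Hence Theorem \ref{t:simple} follows from Theorem \ref{t:main} and the general logarithmic upper bound of \cite{Leb96,Bur98}.
\item Every nonnegative $W\in C^{1,1}(M)$ satisfies $|\nabla W|\leq CW^{1/2}$. For such $W$, part 2 of Theorem \ref{t:main} gives every $\alpha<2/3$, with no further hypothesis on how $W$ vanishes.
\item In rank one the flats are the geodesics, and meeting every flat is geometric control. On a torus the only flat is $M$. On every other compact symmetric space the exponential, polynomial and logarithmic regimes all occur.
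\item For an example take $M=SU(n)$ with $n\geq5$. The flats are the two-sided translates of the diagonal torus. The function $\Re\tr g$ has mean zero on each flat, so it has a zero on each flat. It is at least $1$ along the geodesic $\operatorname{diag}(e^{it},e^{-it},1,\dots,1)$. Let $W=\exp(-1/y)$ where $y=\frac14-(\Re\tr g)^2$ is positive, and $W=0$ elsewhere. Then the supremum of the exponents in \eqref{e:poly} is exactly $1$.
\item By Theorem \ref{t:obs}, if $u_n$ are normalized eigenfunctions, then the support of any weak limit of $|u_n|^2dx$ contains a whole flat.
\item The exponent $\frac{s+2}{s+4}$ is not claimed to be sharp for finite $s$, and better exponents are known on $\Tb^2$ under further hypotheses. Smooth damping with oscillating zeros, such as $e^{-1/x}\sin(1/x)^2$, is covered only with $s=2$. Damping whose support meets every flat while $\omega$ misses one is not treated.
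\end{itemize}

The geometric control condition goes back to Ralston \cite{Ral69} and to Rauch and Taylor \cite{RT74}. Lebeau \cite{Leb96} showed that the logarithmic rate is optimal on spheres. Anantharaman and L\'eautaud \cite{AL14} proved that Schr\"odinger observability implies \eqref{e:poly} with $\alpha=1/2$. On $\Tb^2$ they also proved the bound $\alpha\leq1$, and obtained rates close to $1/t$ under a derivative bound as in Theorem \ref{t:simple}.

The starting point for the present work is \cite{Kle19}, which asks what determines the decay rate in the absence of geometric control. It obtains $\alpha=2/3$ for sufficiently regular damping on $\Tb^2$ that is invariant in one direction, and every $\alpha<4/5$ when such a damping is smooth. On $\Tb^2$ the dependence of the rate on the vanishing and the shape of the damping is now known in considerable detail \cite{DK20,Sun23,Kle25,DKP25,AK26}. Damping that vanishes on a fiber of a product manifold is studied in \cite{BZ15}. On negatively curved surfaces every nonzero smooth damping gives an exponential rate in \eqref{e:gen} \cite{DJN22}.

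Theorem \ref{t:obs} is known in the two extreme cases. For tori see Jaffard \cite{Jaf90}, Haraux \cite{Har89}, Komornik \cite{Kom92}, and Anantharaman and Maci\`a \cite{AM14}. In rank one it follows from Lebeau \cite{Leb92} and Maci\`a \cite{Mac08}. Other integrable systems are treated in action-angle coordinates in \cite{AFM15}, and the disk is treated in \cite{ALM16}. In higher rank the fibration of phase space by invariant tori degenerates along the walls of the Weyl chamber, and eigenfunctions may approach different walls at unrelated speeds. We are not aware of an earlier characterization of observability, or of polynomial decay, on symmetric spaces of higher rank other than tori.

Several ideas below are borrowed. The induction over resonant subspaces follows the torus arguments of \cite{Kom92,AM14}, and the removal of finitely many time frequencies is due to Haraux \cite{Har89}. Coherent states for compact groups are used as in Simon \cite{Sim80}. The operator $\Nc$ of Appendix \ref{s:app} is Kostant's Laplacian \cite{Kos61} in degree zero. The bound on highest weight functions in Lemma \ref{l:max} is classical, compare \cite{Cle88}.

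\subsection{Outline of Proof}
Write $H=-\Delta$, normalize the volume of $M$ to be one, and let $\nm{\cdot}$ be the $L^2$ norm. For large $q$ put
\[
P=H+iqW-q^2 .
\]
Two results of \cite{AL14} will be used. By Theorem 2.3 there, \eqref{e:obs} with $a$ replaced by $W$ implies \eqref{e:poly} with $\alpha=1/2$. By Proposition 2.4 there, which rests on \cite{BT10}, if $W$ annihilates no eigenfunction then \eqref{e:poly} is equivalent to $\nm{P^{-1}}\leq Cq^{1/\alpha-1}$ for large $q$.

If $\omega$ meets every flat, there is a continuous $a$ with $0\leq a\leq W$ almost everywhere and $a>0$ on $\omega$. So part 1 of Theorem \ref{t:main} follows from Theorem \ref{t:obs}. Since $P$ is Fredholm of index zero, part 2 follows from the estimate
\begin{equation}\label{e:res}
\nm{u}\leq Cq^{\frac{2}{s+2}}(\log q)^3\nm{Pu},\qquad u\in H^2(M),\quad q\geq q_0 .
\end{equation}

Write $M=G/K$. Then $L^2(M)=\bigoplus_{\mu\in\Lambda^+}V_\mu$, where $\Lambda^+$ is the part of a lattice $\Lambda\subset\fa$ lying in a closed Weyl chamber. On $V_\mu$ the operator $H$ equals $\lambda_\mu=|\mu+\rho|^2-|\rho|^2$. The \emph{spectrum} of $u=\sum u_\mu$ is the set of $\mu$ with $u_\mu\neq0$. A \emph{polynomial of degree at most $N$} is a function with spectrum in $\{|\mu|\leq N\}$. Appendix \ref{s:app} fixes this notation and proves the facts about it that are needed.

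Section \ref{s:lower} proves the lower bounds. Section \ref{s:obs} reduces \eqref{e:obs} to an estimate for functions whose spectrum has bounded diameter. That estimate is proved in Section \ref{s:cluster}, and it is where the flats enter. Section \ref{s:res} proves \eqref{e:res} by showing that an approximate solution of $Pu=0$ is almost stationary for the \emph{undamped} Schr\"odinger group.

The damping enters through the following inequality.
\begin{lemma}\label{l:damp}
For $u\in H^2(M)$,
\begin{equation}\label{e:damp}
q\nm{W^{1/2}u}^2\leq\nm{Pu}\nm{u}.
\end{equation}
If $P$ is invertible, then $\nm{P^{-1}(qW)^{1/2}}^2\leq\nm{P^{-1}}$.
\end{lemma}
\begin{proof}
The left side of \eqref{e:damp} is the imaginary part of $\ip{Pu,u}$. The same inequality holds for $P^*$. Apply it to $u=(P^*)^{-1}f$ and take adjoints.
\end{proof}

\section{Proof of the lower bounds}\label{s:lower}
Suppose $\nm{u}=1$ and $\nm{Pu}\leq\delta\leq q$, with $\delta>0$. Let $v$ be the solution with data $(u,iqu)$. These data have norm $O(q^2)$ in $H^2\times H^1$. The difference $v-e^{iqt}u$ has zero data and solves the equation with a source of norm at most $\delta$, so its energy is at most $t^2\delta^2$. Hence $E(v,t)^{1/2}\geq q/4$ for $t\leq q/(4\delta)$, and \eqref{e:gen} gives
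\begin{equation}\label{e:qm}
r(t)\geq c/q\qquad\text{for }t\leq q/(4\delta).
\end{equation}
It is therefore enough to find such functions at frequencies $q_n$ comparable to $n$. Part 4 of Theorem \ref{t:main} needs $\delta=O(e^{-cn})$ and part 3 needs $\delta=O(1)$.

\subsection{Damping that misses a flat}\label{s:flat}
After an isometry the flat is $F=\exp(\fa)o$. Choose $\nu\in\Lambda^+$ in the interior of the chamber. The centralizer of $\nu$ in $\fp$ is $\fa$. So by Lemma \ref{l:max} the highest weight function $\phi_\nu$ has modulus one on $F$ and smaller modulus elsewhere. The functions $\phi_\nu^n/\nm{\phi_\nu^n}$ are eigenfunctions with eigenvalues $q_n^2=\lambda_{n\nu}$, and they are $O(e^{-cn})$ outside any fixed neighborhood of $F$.

This proves part 4 of Theorem \ref{t:main}. It also shows that 3 implies 1 in Theorem \ref{t:obs}. That 2 implies 3 is immediate.

\subsection{Damping that misses a geodesic}
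After an isometry the geodesic is $\exp(tX)o$, with $X\in\fa$ dominant. Averaging a cutoff over the closure of $\exp(\Rb X)$ gives $\chi\in C^\infty(M)$ with $X\chi=0$, $\chi(o)=1$ and $\chi W=0$. Let $S$ be the set of simple roots not orthogonal to $X$, and use the notation of Lemma \ref{l:levi}.

Each root takes a discrete set of values on $\Lambda$. So there are $\nu_n=nX+O(1)$ in $\Lambda$ that are orthogonal to the simple roots outside $S$, and they are dominant for large $n$. Put
\[
\varphi_n=\phi_{\nu_n}/\nm{\phi_{\nu_n}},\qquad q_n^2=\lambda_{\nu_n},\qquad u_n=\Pi(\chi\varphi_n).
\]
The operator $H_L$ commutes with $\Pi$ and equals $H$ on its range. Also $Y\varphi_n=i\ip{\nu_n,Y}\varphi_n$ for $Y\in\fl$. Therefore
\[
(H-q_n^2)u_n=\Pi\big((H_L\chi-2i\,\nu_n\chi)\varphi_n\big)=O_{L^2}(1),
\]
because the derivative $\nu_n\chi=(\nu_n-nX)\chi$ is bounded.

Next we show that
\begin{equation}\label{e:close}
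\nm{u_n-\chi\varphi_n}^2=O(1/n).
\end{equation}
Up to an error $O(n^{-\infty})$ in $C^1$, we may replace $\chi$ by a polynomial $\chi_n$ of degree at most $n^{1/4}$. The spectrum of $\chi_n\varphi_n$ lies within $n^{1/4}$ of $\nu_n$, and so do all weights of the $L$-module that it generates. Thus only terms with $|\zeta|\leq2n^{1/4}$ occur in \eqref{e:gap}. For these terms $\ip{X,\zeta}\geq c$, and so $\Nc\geq cn-Cn^{1/2}$. On the other hand
\[
\ip{\Nc(\chi_n\varphi_n),\chi_n\varphi_n}=\sum_{\beta\in\Phi_S}\nm{(Z_\beta\chi_n)\varphi_n}^2=O(1).
\]
This gives \eqref{e:close}.

By Lemma \ref{l:conc} and \eqref{e:close}, $\nm{u_n}\geq c$. Since $\chi W=0$, \eqref{e:close} also gives $q_n\nm{W^{1/2}u_n}^2=O(1)$. If $P$ is not invertible at $q=q_n$, it has a kernel and there is nothing to prove. Otherwise write $u_n=P^{-1}\big((H-q_n^2)u_n+iq_nWu_n\big)$. Lemma \ref{l:damp} gives
\[
c\leq C\nm{P^{-1}}+C\nm{P^{-1}}^{1/2}.
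\]
So $\nm{P^{-1}}$ is bounded below at $q=q_n$, and \eqref{e:qm} proves part 3 of Theorem \ref{t:main}.

\section{Proof of the observability estimate \eqref{e:obs}}\label{s:obs}
In this section and the next, $a\geq0$ is continuous and does not vanish identically on any flat. The estimate \eqref{e:obs} is the case $\fb=\fa$ of the following statement.

\begin{proposition}\label{p:ind}
Let $\fb$ be a linear subspace of $\fa$ and let $T>0$. There is $c>0$ such that \eqref{e:obs} holds for every $u$ whose spectrum lies in a translate of $\fb$. The constant does not depend on the translate.
\end{proposition}

The proof is by induction on $\dim\fb$. It combines an estimate on bounded clusters with an estimate at high frequency.

\subsection{Cluster Estimate}
\begin{lemma}\label{l:cluster}
For every $R\geq0$ there is $c_R>0$ such that
\[
\int_M a|f|^2\geq c_R\nm{f}^2
\]
whenever the spectrum of $f$ lies in a closed ball of radius $R$. The constant does not depend on the center of the ball.
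\end{lemma}
This lemma is proved in Section \ref{s:cluster}. With $R=0$ it gives Proposition \ref{p:ind} for $\fb=\{0\}$.

\subsection{High Frequency Estimate}
Assume Proposition \ref{p:ind} for all subspaces of dimension less than $\dim\fb$ and all times. Given a translate of $\fb$, let $\mu_*$ be its closest point to $-\rho$. On this translate
\begin{equation}\label{e:quad}
\lambda_\mu=|\mu-\mu_*|^2+\text{constant}.
\end{equation}
Fix $\eta\in C_0^\infty(0,T/2)$ with $0\leq\eta\leq1$ and $\eta=1$ on some interval. For real $b\in C(M)$ put
\begin{equation}\label{e:Q}
\Qc_b(u)=\int\eta(t)\int_M b\,|e^{itH}u|^2\,dx\,dt=\sum_{\mu,\mu'}\widehat\eta(\lambda_{\mu'}-\lambda_\mu)\ip{bu_\mu,u_{\mu'}}.
\end{equation}
Then $|\Qc_a(u)-\Qc_b(u)|\leq T\nm{a-b}_\infty\nm{u}^2$. If $b$ is a polynomial of degree at most $N$, only pairs with $|\mu-\mu'|\leq N$ contribute, by \eqref{e:band}. So changing each coefficient $\widehat\eta(\lambda_{\mu'}-\lambda_\mu)$ of such a pair by at most $\e$ changes the sum by at most $C_b\,\e\nm{u}^2$.

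\begin{lemma}\label{l:high}
There are $R,c>0$, independent of the translate, such that $\Qc_a(u)\geq c\nm{u}^2$ whenever the spectrum of $u$ lies in $\{\mu\in\mu_*+\fb:|\mu-\mu_*|>R\}$.
\end{lemma}
\begin{proof}
Fix a unit vector $X\in\fb$ and let $\fb_X=\fb\cap X^\perp$. By the induction hypothesis there is $c_X>0$ such that $\Qc_a(u)\geq c_X\nm{u}^2$ for spectrum in any translate of $\fb_X$. Choose a real polynomial $b$, of degree at most $N$ say, with $T\nm{a-b}_\infty\leq c_X/8$.

There are finitely many $\tau\in\Lambda\cap\fb$ with $|\tau|\leq N$ and $\ip{\tau,X}\neq0$. Hence there is an open cone $\Gamma_X\subset\fb$ containing $X$ on which $|\ip{\xi,\tau}|\geq c|\xi|$ for all such $\tau$. For $\mu-\mu_*\in\Gamma_X$, \eqref{e:quad} gives
\[
|\lambda_{\mu+\tau}-\lambda_\mu|\geq2c|\mu-\mu_*|-N^2 .
\]
Let $u$ have spectrum in $\mu_*+\Gamma_X$, at distance more than $R_X$ from $\mu_*$. If $R_X$ is large, the pairs with $\mu'-\mu\notin\fb_X$ contribute at most $\frac14c_X\nm{u}^2$ to $\Qc_b(u)$ in absolute value. The remaining pairs give the sum of $\Qc_b$ over the components of $u$ on the cosets of $\fb_X$. This sum is at least $\frac78c_X\nm{u}^2$. Therefore
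\begin{equation}\label{e:cone}
\Qc_a(u)\geq\tfrac12c_X\nm{u}^2 .
\end{equation}

Finitely many cones $\Gamma_{X_j}$ cover $\fb\setminus\{0\}$. Let $c_*=\min_j c_{X_j}/2$. Choose real smooth functions $\chi_j$, homogeneous of degree zero and supported in these cones, with $\sum\chi_j^2=1$. Put $u^j=\sum_\mu\chi_j(\mu-\mu_*)u_\mu$, so that $\sum_j\nm{u^j}^2=\nm{u}^2$.

Choose a new real polynomial $b$, of degree at most $N$, with $T\nm{a-b}_\infty\leq c_*/8$. If $|\mu-\mu'|\leq N$ and both points are at distance more than $R\geq 2N$ from $\mu_*$, then
\[
\sum_j\chi_j(\mu-\mu_*)\chi_j(\mu'-\mu_*)=1+O(N/R).
\]
So for large $R$ we have $|\Qc_b(u)-\sum_j\Qc_b(u^j)|\leq\frac14c_*\nm{u}^2$. Applying \eqref{e:cone} to each $u^j$ gives $\Qc_a(u)\geq\frac12c_*\nm{u}^2$. None of these choices involved $\mu_*$.
\end{proof}

\subsection{Combination of Estimates}
\begin{proof}[Proof of Proposition \ref{p:ind}]
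Let $u$ have spectrum in $\mu_*+\fb$, and write $O(u)^2$ for the left side of \eqref{e:obs}. Let $\mu_1,\dots,\mu_m$ be the points of the spectrum within distance $R$ of $\mu_*$, with $R$ from Lemma \ref{l:high}. Then $m\leq m_R$, where $m_R\geq1$ depends only on $R$ and $\Lambda$. Fix a smooth probability density $\varphi$ supported in $[0,T/(2m_R)]$, and put
\[
F(\lambda)=\prod_{j=1}^m\left(1-\int\varphi(t)e^{it(\lambda-\lambda_{\mu_j})}\,dt\right).
\]
Then $F(H)=\int e^{itH}\,d\vartheta(t)$ for a measure $\vartheta$ on $[0,T/2]$ of total variation at most $2^{m_R}$. Since $F(\lambda_{\mu_j})=0$, Lemma \ref{l:high} applies to $F(H)u$. With Minkowski's inequality it gives
\[
\nm{F(H)u}\leq C\Qc_a(F(H)u)^{1/2}\leq C\,O(u).
\]
By \eqref{e:quad} there is $R'$, independent of the translate, such that $|F(\lambda_\mu)|\geq1/2$ for $|\mu-\mu_*|>R'$. Split $u=u'+u''$, where $u''$ is the part with $|\mu-\mu_*|>R'$. Then $\nm{u''}\leq C\,O(u)$. Lemma \ref{l:cluster}, applied to $e^{itH}u'$ at each time, gives
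\[
\nm{u'}\leq C\,O(u')\leq C\,O(u)+C\nm{u''}\leq C\,O(u).
\]
This closes the induction.
\end{proof}

\section{Proof of the cluster estimate, Lemma \ref{l:cluster}}\label{s:cluster}
Suppose the lemma fails. Then there are a finite set $B\subset\Lambda$, weights $\mu_n\in\Lambda^+$, and functions $f_n$ with spectrum in $\mu_n+B$, such that
\begin{equation}\label{e:contra}
\nm{f_n}=1,\qquad\int_M a|f_n|^2\to0 .
\end{equation}
Pass to a subsequence along which, for each simple root $\beta$, the number $\ip{\mu_n,\beta}$ is either constant or tends to infinity. Let $S$ be the set of simple roots of the second kind, and use the notation of Lemma \ref{l:levi}. No relation between the rates of divergence is assumed.

The plan is to write $f_n$ as a superposition of coherent states and then to estimate each coherent state. Every such state concentrates on a submanifold that contains a flat.

\subsection{Reduction to coherent states}
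Put $k_\mu=(\dim V_\mu/\dim\Tc_\mu)^{1/2}$. For $f\in L^2(M)$ and $g\in G$ define
\[
Jf(g)=\sum_\mu k_\mu\,\Pi\,\pi(g)^{-1}f_\mu .
\]
For an operator $A$ defined on $V_\mu$, Schur orthogonality gives
\begin{equation}\label{e:schur}
\int_G\nm{A\pi(g)^{-1}f_\mu}^2dg=\frac{\nm{A}_{HS}^2}{\dim V_\mu}\nm{f_\mu}^2 .
\end{equation}
So $J$ is an isometry from $L^2(M)$ into $L^2(G;L^2(M))$. Write $b_g(x)=b(gx)$.

\begin{lemma}\label{l:toep}
For every $b\in C(M)$,
\[
\int_M b|f_n|^2=\int_G\int_M b_g\,|Jf_n(g)|^2\,dx\,dg+o(1).
\]
\end{lemma}
\begin{proof}
By uniform approximation we may take $b$ to be a polynomial. Then only a bounded number of weights $\mu,\mu'$ occur below, all at bounded distance from $\mu_n$. By Lemma \ref{l:levi},
\begin{equation}\label{e:dims}
k_{\mu'}/k_\mu\to1,\qquad \dim V_{\mu'}/\dim V_\mu=O(1).
\end{equation}

The lowest eigenvalue of $\Nc$ on $V_\mu\ominus\Tc_\mu$ tends to infinity with $n$. To see this, use \eqref{e:gap}. If $\ip{\rho,\zeta}$ is large, the eigenvalue is large. If $\ip{\rho,\zeta}$ is bounded, there are only finitely many possible $\zeta$, and for each of them $\ip{\mu,\zeta}\to\infty$.

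Let $e$ be a fixed polynomial and let $\psi\in\Tc_{\mu'}$. For $\beta\in\Phi_S$ we have $Z_\beta(\bar e\psi)=(Z_\beta\bar e)\psi$, so $\ip{\Nc(\bar e\psi),\bar e\psi}\leq C\nm{\psi}^2$. It follows that $\nm{(1-\Pi)(\bar e\psi)_\mu}=o(1)\nm{\psi}$. Let $\Pi_{\mu'}$ be the projection onto $\Tc_{\mu'}$. Taking adjoints, the operator
\[
A=\Pi_{\mu'}\,e\,(1-\Pi)\big|_{V_\mu}
\]
has norm $o(1)$. Its rank is at most $\dim\Tc_{\mu'}$. By \eqref{e:schur} and \eqref{e:dims},
\begin{equation}\label{e:err}
\int_G k_{\mu'}^2\nm{A\pi(g)^{-1}(f_n)_\mu}^2dg\leq\frac{\dim V_{\mu'}}{\dim V_\mu}\nm{A}^2=o(1).
\end{equation}

Now
\[
J(bf_n)(g)=\sum_{\mu,\mu'}k_{\mu'}\Pi_{\mu'}\,b_g\,\big(\Pi+(1-\Pi)\big)\pi(g)^{-1}(f_n)_\mu .
\]
The function $b_g$ is a combination of finitely many fixed polynomials $e$, with coefficients bounded in $g$. So the terms containing $1-\Pi$ are $o(1)$ in $L^2(G;L^2(M))$, by \eqref{e:err}. In the other terms $k_{\mu'}$ may be replaced by $k_\mu$, by \eqref{e:dims}. Thus $J(bf_n)(g)=\Pi\,b_g\,Jf_n(g)+o(1)$. Pair this with $Jf_n$ and use that $J$ is an isometry.
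\end{proof}

\subsection{Estimate of a coherent state}
Discard finitely many terms, so that $\ip{\mu_1+\tau,\beta}\geq0$ for all $\tau\in B$ and $\beta\in S$. Put $\nu_n=\mu_n-\mu_1$. For large $n$ this weight lies in $\Lambda^+$ and satisfies the hypotheses of Lemma \ref{l:conc}. Also $\mu_1+\tau\in\Lambda^+$ whenever $\tau\in B$ and $\mu_n+\tau\in\Lambda^+$.

The function $\phi_{\nu_n}$ spans a one-dimensional $L$-module, and $\phi_{\nu_n}\phi_{\mu_1+\tau}=\phi_{\mu_n+\tau}$. Hence $\Tc_{\mu_n+\tau}=\phi_{\nu_n}\Tc_{\mu_1+\tau}$, and
\begin{equation}\label{e:factor}
Jf_n(g)\in\phi_{\nu_n}\Pc,\qquad\text{where}\quad\Pc=\bigoplus_{\tau\in B,\ \mu_1+\tau\in\Lambda^+}\Tc_{\mu_1+\tau}.
\end{equation}
The space $\Pc$ is finite dimensional and does not depend on $n$.

Restriction to the orbit $Lo$ is injective on $\Pc$. Indeed, its kernel is an $L$-submodule of a sum of inequivalent irreducible modules, so it is a sum of some of them. But each of them contains a function $\phi_{\mu_1+\tau}$ that equals $1$ at $o$.

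Let $m$ be the $L$-invariant probability measure on $Lo$. This orbit is a connected analytic submanifold, so a nonzero $p\in\Pc$ is nonzero on a dense open subset of it. The orbit contains the flat $\exp(\fa)o$, so each $a_g$ is positive on a nonempty open subset of it. Thus $\int a_g|p|^2dm>0$. By compactness of $G$ and of the unit sphere of $\Pc$, there is $c>0$ with
\[
\int a_g|p|^2\,dm\geq 2c\int|p|^2\,dm\qquad\text{for all }g\in G,\ p\in\Pc .
\]
By Lemma \ref{l:conc}, the normalized measures $|\phi_{\nu_n}|^2dx$ converge weakly to $m$. The convergence is uniform on compact families of continuous functions. So for large $n$,
\begin{equation}\label{e:coh}
\int_M a_g|\phi_{\nu_n}p|^2\geq c\nm{\phi_{\nu_n}p}^2\qquad\text{for all }g\in G,\ p\in\Pc .
\end{equation}

\subsection{End of Proof of Lemma \ref{l:cluster}}
By \eqref{e:factor}, the estimate \eqref{e:coh} applies to $Jf_n(g)$. Integrate it over $G$ and use Lemma \ref{l:toep}. This gives $\int_M a|f_n|^2\geq c-o(1)$, which contradicts \eqref{e:contra}. Lemma \ref{l:cluster} is proved, and with it Theorem \ref{t:obs}. \qed

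\section{Proof of the resolvent estimate \eqref{e:res}}\label{s:res}
For a function $b$, write $b_t=e^{itH}be^{-itH}$ for the conjugated multiplication operator. If the operators $W_t$ commuted, a wave losing little energy would evolve almost freely. The purpose of this section is to prove enough commutation, on a short time interval, to reach the same conclusion. The large part of the damping will be replaced by the exponential of a polynomial.

\subsection{Finite propagation}
Say that a bounded operator $A$ has \emph{propagation at most $r$} if $\ip{Af,g}=0$ whenever the supports of $f$ and $g$ are at distance more than $r$. Such bounds add under composition.

\begin{lemma}\label{l:prop}
If $b$ is a polynomial of degree at most $\kappa$, then $b_t$ has propagation at most $2\kappa|t|$.
\end{lemma}
\begin{proof}
It is enough to treat $b\in V_\nu$ with $|\nu|\leq\kappa$. Let $e$ be the column vector formed by an orthonormal basis of $V_\nu$, and let $Y_j$ be an orthonormal basis of $\fg$. Then $Y_je=A_je$ for constant skew-Hermitian matrices $A_j$, and $\sum A_j^2=-\lambda_\nu$. The first order system $\Dc=\sum A_jY_j$ is symmetric and commutes with $H$. For scalar $f$, the product rule gives
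\[
(H+2\Dc+\lambda_\nu)(ef)=e\,Hf .
\]
Therefore
\[
e^{itH}\big(e\;e^{-itH}f\big)=e^{-it(2\Dc+\lambda_\nu)}(ef).
\]
At a covector $\xi$ the symbol of $\Dc$ is, up to a factor $i$, the matrix by which $\sum\xi(Y_j)Y_j\in\fg$ acts on $V_\nu$. That element has length $|\xi|$, so the symbol has norm at most $|\nu||\xi|$. By finite speed of propagation for symmetric hyperbolic systems \cite{Che73}, $e^{-2it\Dc}$ has propagation at most $2|\nu||t|$.
\end{proof}

\begin{lemma}\label{l:bern}
Let $\sigma$ be a real function with Lipschitz constant $\ell$, and let $A$ have propagation at most $r$. For integers $k\geq0$ and real $y$,
\[
\nm{\ad_\sigma^kA}\leq(\ell r)^k\nm{A},\qquad\nm{e^{y\sigma}Ae^{-y\sigma}}\leq e^{|y|\ell r}\nm{A}.
\]
\end{lemma}
\begin{proof}
Let $\sigma_\e$ be $\sigma$ rounded to the nearest multiple of $\e$. Then $z\mapsto e^{iz\sigma_\e}Ae^{-iz\sigma_\e}$ is an exponential polynomial with frequencies of size at most $\ell r+\e$. On the real axis it is bounded by $\nm{A}$. Apply Bernstein's inequality and the Phragm\'en--Lindel\"of principle to its matrix elements, and let $\e\to0$.
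\end{proof}

\subsection{Commutator Estimate}
In this subsection and the next, $\sigma$ is a real polynomial of degree at most $\kappa$ satisfying
\begin{equation}\label{e:sigma}
|\nabla\sigma|\leq C_1\kappa,\qquad|\sigma|\leq m,\qquad m\geq1 .
\end{equation}
Put $w=e^\sigma$ and $T_0=c_1/(m\kappa^2)$, where $c_1>0$ is small depending only on $C_1$.

\begin{lemma}\label{l:acc}
For every interval $I\subset[-T_0,T_0]$,
\[
\Big\|\,w\Big(1+\int_Iw_t^2\,dt\Big)^{-1}w^{-1}\Big\|\leq1 .
\]
\end{lemma}
\begin{proof}
Fix $|t|\leq T_0$. Let $A=\pm\sigma$, $B=\sigma_t$ and $\theta=2C_1\kappa^2|t|$, so that $m\theta\leq2C_1c_1$. Conjugating by $e^{-itH}$ turns $\ad_B^kA$ into $\pm\ad_\sigma^k\sigma_{-t}$. By Lemmas \ref{l:prop} and \ref{l:bern}, its norm is at most $m\theta^k$. Also $\ad_B^kA$ has propagation at most $2k\kappa|t|$. So for $0\leq y\leq1$, Lemma \ref{l:bern} gives
\[
\nm{e^{yA}\big(e^BAe^{-B}-A\big)e^{-yA}}\leq m\sum_{k\geq1}\frac{(\theta e^\theta)^k}{k!}\leq Cm\theta .
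\]
The operator $U(y)=e^{yA}e^Be^{-yA}e^{-B}$ satisfies $U(0)=1$ and
\[
U'(y)=e^{yA}\big(A-e^BAe^{-B}\big)e^{-yA}\,U(y).
\]
Hence $\nm{U(1)-1}\leq1/4$ if $c_1$ is small. In other words,
\[
w^{\pm1}w_tw^{\mp1}=U_\pm w_t\qquad\text{with}\quad\nm{U_\pm-1}\leq1/4 .
\]
The two operators on the left are adjoint to each other. Therefore
\[
\Re\ip{ww_t^2w^{-1}f,f}=\Re\ip{U_+w_tf,U_-w_tf}\geq0 .
\]
Integrating over $I$ shows that $w(1+\int_Iw_t^2\,dt)w^{-1}$ has real part at least $1$. Its inverse is thus a contraction.
\end{proof}

\subsection{Short Time Estimate}
\begin{lemma}\label{l:short}
Suppose $(H-q^2)u=wg+f$ with $f,g\in L^2(M)$. For $0\leq\tau\leq T_0$,
\[
\nm{e^{i\tau(H-q^2)}u-u}\leq C\delta,\qquad\text{where}\quad\delta=\tau^{1/2}\big(\nm{wu}+\nm{g}\big)+\tau\nm{f}
\]
and $C$ is an absolute constant.
\end{lemma}
\begin{proof}
Let $u(t),g(t),f(t)$ be the images of $u,g,f$ under $e^{it(H-q^2)}$. Then
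\[
u'(t)=i\big(w_tg(t)+f(t)\big),\qquad\nm{w_tu(t)}=\nm{wu}.
\]
For $0\leq t\leq\tau$ put
\[
G(t)=\Big(1+\int_t^\tau w_{t'}^2\,dt'\Big)^{-1},\qquad \Psi(t)=\ip{(1-G(t))u(t),u(t)}.
\]
Then $0\leq G(t)\leq1$, $G'(t)=G(t)w_t^2G(t)$ in the strong sense, and $\Psi(\tau)=0$. By Lemma \ref{l:acc}, conjugated by $e^{itH}$, we have $\nm{w_tG(t)u(t)}\leq\nm{wu}$. Consequently
\begin{align*}
-\Psi'(t)&=\nm{w_tG(t)u(t)}^2-2\Re\ip{u'(t),(1-G(t))u(t)}\\
&\leq\nm{wu}^2+4\nm{g}\nm{wu}+2\nm{f}\Psi(t)^{1/2}.
\end{align*}
Integrating gives $\max\Psi\leq C\delta^2$. With $G=G(0)$, this shows that
\[
\nm{(1-G)^{1/2}u(0)}\leq C\delta .
\]
The same argument with $\int_0^t$ in place of $\int_t^\tau$ gives $\nm{(1-G)^{1/2}u(\tau)}\leq C\delta$.

On the other hand, $\int_0^\tau\nm{w_tG^{1/2}z}^2dt\leq\nm{z}^2$ for every $z\in L^2(M)$. Pairing $\int_0^\tau u'(t)\,dt$ with $G^{1/2}z$ therefore gives
\[
\nm{G^{1/2}(u(\tau)-u(0))}\leq\tau^{1/2}\nm{g}+\tau\nm{f}\leq\delta .
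\]
Since $G+(1-G)=1$, these three bounds prove the lemma.
\end{proof}

\subsection{End of Proof of \eqref{e:res}}
Put
\[
V=qW,\qquad h=q^{-\frac1{s+2}},\qquad\kappa=2h^{-1}\log q,\qquad\Omega=\{V\geq2C_0h^{-2}\}.
\]
Since $qh^s=h^{-2}$, the hypothesis \eqref{e:reg} shows that
\begin{equation}\label{e:slow}
V(y)\leq2C_0V(x)\qquad\text{if }y\in\Omega\text{ and }d(x,y)\leq h .
\end{equation}
Define
\[
\sigma_0(x)=\max\Big(-\log q,\ \sup_{y\in\Omega}\big(\tfrac12\log V(y)-\kappa\,d(x,y)\big)\Big).
\]
This function is $\kappa$-Lipschitz, and $|\sigma_0|\leq\log q$ for large $q$. On $\Omega$ we have $e^{2\sigma_0}\geq V$. Points $y$ with $d(x,y)>h$ contribute less than $-\log q$ to the supremum. So \eqref{e:slow} gives $e^{2\sigma_0}\leq2C_0V+q^{-2}$ everywhere.

Let $\sigma=\chi(H/\kappa^2)\sigma_0$, where $\chi\in C_0^\infty(-1,1)$ is real and equals $1$ near $0$. By the semiclassical functional calculus \cite[Chapter 14]{Zwo12}, the kernel of $\chi(H/\kappa^2)$ is $O(\kappa^{\dim M}(1+\kappa\,d(x,y))^{-N})$ for every $N$. This operator preserves constants and commutes with the Killing fields. Hence $|\sigma-\sigma_0|\leq C$, and \eqref{e:sigma} holds with $m=C\log q$. Since $\lambda_\mu\geq|\mu|^2$, the function $\sigma$ is a polynomial of degree at most $\kappa$. Thus $w=e^\sigma$ satisfies
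\begin{equation}\label{e:w}
V\leq Cw^2\ \text{ on }\Omega,\qquad w^2\leq C(V+q^{-2})\ \text{ on }M,
\end{equation}
and $T_0^{-1}$ is comparable to $q^{\frac2{s+2}}(\log q)^3$.

Now let $u\in H^2(M)$ and put $D=\nm{Pu}\nm{u}$. Write $(H-q^2)u=wg+f$ with
\[
g=-i\,1_\Omega\,w^{-1}Vu,\qquad f=Pu-i\,1_{M\setminus\Omega}Vu .
\]
By \eqref{e:damp} and \eqref{e:w},
\[
\nm{g}^2\leq CD,\qquad\nm{wu}^2\leq CD+Cq^{-2}\nm{u}^2,\qquad\nm{f}^2\leq2\nm{Pu}^2+Ch^{-2}D .
\]
Divide $[0,t]$ into $\lceil1/T_0\rceil$ equal intervals and apply Lemma \ref{l:short} on each. Since $h^{-2}\leq CT_0^{-1}$, this gives
\[
\sup_{0\leq t\leq1}\nm{e^{it(H-q^2)}u-u}^2\leq CT_0^{-1}D+C\nm{Pu}^2+CT_0^{-1}q^{-2}\nm{u}^2 .
\]
Finally apply \eqref{e:obs} with $T=1$ and $a\leq W$, and use \eqref{e:damp} once more:
\begin{align*}
\nm{u}^2&\leq C\nm{W^{1/2}u}^2+C\sup_{0\leq t\leq1}\nm{e^{it(H-q^2)}u-u}^2\\
&\leq CT_0^{-1}\nm{Pu}\nm{u}+C\nm{Pu}^2+o(1)\nm{u}^2 .
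\end{align*}
Hence $\nm{u}\leq CT_0^{-1}\nm{Pu}$ for large $q$. This is \eqref{e:res}, and the proof of Theorem \ref{t:main} is complete. \qed

\appendix
\section{Harmonic Analysis on Symmetric Spaces}\label{s:app}
This appendix recalls the standard structure theory from \cite{Hel78,Hel84}, and then proves three lemmas about highest weight vectors.

Write $M=G/K$. Here $G$ is a finite cover of the identity component of the isometry group, chosen to be the product of a torus and a simply connected group, and $K$ is the stabilizer of a point $o$. Let $\fg=\fk\oplus\fp$ be the Cartan decomposition. Fix an invariant inner product on $\fg$ that makes this decomposition orthogonal and gives the metric on $\fp=T_oM$. The group acts by $\pi(g)f(x)=f(g^{-1}x)$, and $Y\in\fg$ is identified with the vector field $d\pi(Y)$. For an orthonormal basis $Y_j$ of $\fg$,
\[
H=-\sum Y_j^2,\qquad\sum\xi(Y_j)^2=|\xi|^2\quad\text{for }\xi\in T^*M .
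\]

Let $\fa\subset\fp$ be maximal abelian, and let $\ft\supset\fa$ be maximal abelian in $\fg$. The flats are the sets $g\exp(\fa)o$. A function has weight $\gamma\in\ft$ if $Yf=i\ip{\gamma,Y}f$ for all $Y\in\ft$. Choose the positive roots so that the dominant elements of $\fa$ form a closed Weyl chamber of the restricted root system. Every element of $\fp$ is then $K$-conjugate to a dominant element of $\fa$. Let $\rho$ be half the sum of the positive roots. Let $Z_\beta$ be unit root vectors, so that $[Z_\beta,Z_\beta^*]=-i\beta$.

The Cartan--Helgason theorem states that there is a lattice $\Lambda$ spanning $\fa$ such that
\[
L^2(M)=\bigoplus_{\mu\in\Lambda^+}V_\mu .
\]
Here $\Lambda^+$ is the set of dominant elements of $\Lambda$, and $V_\mu$ is irreducible with highest weight $\mu$. Its highest weight vector $\phi_\mu$ can be normalized by $\phi_\mu(o)=1$, and then $\phi_\mu\phi_\nu=\phi_{\mu+\nu}$. For connected $K$ this is \cite[Chapter V, Theorem 4.1]{Hel84}, combined with Fourier series on the torus factor. In general let $K_0$ be the identity component of $K$. The finite group $K/K_0$ acts on each $V_\mu\subset L^2(G/K_0)$ by a character that depends additively on $\mu$, so one passes to a sublattice of finite index.

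Polynomials are real analytic and dense in $C(M)$. The weights of $V_\nu$ have length at most $|\nu|$, and every highest weight in $V_\mu\otimes V_\nu$ is $\mu$ plus a weight of $V_\nu$. So for a polynomial $b$ of degree at most $N$,
\begin{equation}\label{e:band}
\ip{bu_\mu,u_{\mu'}}=0\qquad\text{if }|\mu-\mu'|>N .
\end{equation}

Let $S$ be a set of simple roots. Let $\Phi_S$ be the set of positive roots whose expansion in simple roots involves an element of $S$, and let $\rho_S$ be half their sum. Let $L\subset G$ be the connected subgroup whose Lie algebra $\fl$ contains $\ft$ and has as roots those not in $\pm\Phi_S$. Define
\[
\Tc_\mu=\{\psi\in V_\mu:Z_\beta\psi=0\text{ for all }\beta\in\Phi_S\},\qquad\Nc=\sum_{\beta\in\Phi_S}Z_\beta^*Z_\beta,\qquad H_L=-\sum Y_j^2-2i\rho_S,
\]
where the last sum is over an orthonormal basis of $\fl$. Let $\Pi$ be the orthogonal projection onto $\bigoplus_\mu\Tc_\mu$.

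\begin{lemma}\label{l:levi}
The space $\Tc_\mu$ is the irreducible $L$-module generated by $\phi_\mu$, and
\[
\dim\Tc_\mu=\prod_{\beta>0,\ \beta\notin\Phi_S}\frac{\ip{\mu+\rho,\beta}}{\ip{\rho,\beta}},\qquad\frac{\dim V_\mu}{\dim\Tc_\mu}=\prod_{\beta\in\Phi_S}\frac{\ip{\mu+\rho,\beta}}{\ip{\rho,\beta}} .
\]
Also $H=H_L+2\Nc$. On an irreducible $L$-submodule of $V_\mu\ominus\Tc_\mu$ with highest weight $\mu-\zeta$,
\begin{equation}\label{e:gap}
2\Nc=2\ip{\mu+\rho,\zeta}-|\zeta|^2\geq2\ip{\rho,\zeta},
\end{equation}
and $\zeta$ is a sum of simple roots at least one of which lies in $S$.
\end{lemma}
\begin{proof}
The span of the $Z_\beta$ with $\beta\in\Phi_S$ is $L$-invariant, so $\Tc_\mu$ is an $L$-module. An $L$-highest vector in it is killed by all positive root vectors, so it is a multiple of $\phi_\mu$. The dimension formulas are Weyl's, since $\rho_S$ is orthogonal to the roots of $\fl$.

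The commutation relation for $Z_\beta$ gives $H=H_L+2\Nc$. On an irreducible $L$-module of highest weight $\gamma$, the operator $H_L$ equals $|\gamma+\rho|^2-|\rho|^2$. This gives the equality in \eqref{e:gap}, and $|\mu-\zeta|\leq|\mu|$ gives the inequality. Finally, $\zeta$ is a sum of simple roots. If none of them were in $S$, then no $\mu-\zeta+\beta$ with $\beta\in\Phi_S$ would be a weight of $V_\mu$, and the highest vector would lie in $\Tc_\mu$.
\end{proof}

\begin{lemma}\label{l:max}
Let $\nu\in\Lambda^+$, and let $L_\nu$ be the centralizer of $\nu$ in $G$. Then $|\phi_\nu|\leq1$, with equality exactly on $L_\nu o$.
\end{lemma}
\begin{proof}
The group $L_\nu$ is connected and acts on $\phi_\nu$ by a character, so $|\phi_\nu|=1$ on $L_\nu o$. It remains to show that every maximum point $x=go$ of $|\phi_\nu|$ lies in this orbit.

At such a point $Y\phi_\nu/\phi_\nu$ is imaginary for each $Y\in\fg$, so it equals $i\ip{\xi,Y}$ for some $\xi\in\fg$. This functional vanishes on the isotropy algebra of $x$, so $\xi\in\Ad(g)\fp$. Its complex linear extension vanishes on the positive root vectors. As $\xi$ is real, it also vanishes on the negative ones. On $\ft$ it equals $i\ip{\nu,\cdot}$, and so $\xi=\nu$.

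Thus $\Ad(g^{-1})\nu\in\fp$. This element is $K$-conjugate to a dominant element of $\fa$. That element must be $\nu$, because each adjoint orbit contains only one dominant element. Hence $g\in L_\nu K$.
\end{proof}

\begin{lemma}\label{l:conc}
Let $\nu_n\in\Lambda^+$. Suppose that $\ip{\nu_n,\beta}\to\infty$ for $\beta\in S$, and that $\ip{\nu_n,\beta}=0$ for the other simple roots. Then the probability measures $m_n=|\phi_{\nu_n}|^2dx/\nm{\phi_{\nu_n}}^2$ converge weakly to the $L$-invariant probability measure on $Lo$.
\end{lemma}
\begin{proof}
Put $\psi_\nu(g)=\ip{\pi(g)\phi_\nu,\phi_\nu}/\nm{\phi_\nu}^2$ and $c_\nu=\int_{K_0}\psi_\nu(k)\,dk$. The average of $\phi_\nu$ over $K_0$ is the zonal spherical function, whose squared norm is $1/\dim V_\nu$. Therefore
\begin{equation}\label{e:norm}
\nm{\phi_\nu}^2=\frac1{c_\nu\dim V_\nu}.
\end{equation}

We claim that $0\leq\psi_\nu\leq1$ on $K_0$. The upper bound is clear. For the lower bound use the Bruhat decomposition of the noncompact dual group. It shows that a dense set of $k\in K_0$ can be written as $\bar n\,z\exp(iY)\,n$. Here $n$ and $\bar n^*$ lie in the Iwasawa nilpotent subgroup, $z\in K_0$ centralizes $\fa$, and $Y\in\fa$. The elements $n$, $\bar n^*$ and $z$ all fix $\phi_\nu$; for $z$ this is part of \cite[Chapter V, Theorem 4.1]{Hel84}. So $\psi_\nu(k)=e^{-\ip{\nu,Y}}>0$, which proves the claim.

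The vector $\phi_\nu\otimes\phi_{\nu'}$ generates a copy of $V_{\nu+\nu'}$, so $\psi_{\nu+\nu'}=\psi_\nu\psi_{\nu'}$. With the claim this gives $c_{\nu+\nu'}\leq c_\nu$.

Fix $\nu'=\nu_{n_0}$ with $n_0$ so large that $L_{\nu'}=L$. By \eqref{e:norm} and the dimension formulas,
\[
\int|\phi_{\nu'}|^2\,dm_n=\frac{\nm{\phi_{\nu_n+\nu'}}^2}{\nm{\phi_{\nu_n}}^2}\geq\frac{\dim V_{\nu_n}}{\dim V_{\nu_n+\nu'}}\longrightarrow1 .
\]
By Lemma \ref{l:max}, every weak limit of $m_n$ is supported on $Lo$. Each $m_n$ is $L$-invariant, and this determines the limit.
\end{proof}

\begin{thebibliography}{DKP25}

\bibitem[AFM15]{AFM15}
N.~Anantharaman, C.~Fermanian-Kammerer, and F.~Maci\`a.
Semiclassical completely integrable systems: long-time dynamics and observability via two-microlocal Wigner measures.
{\em Amer. J. Math.}, 137:577--638, 2015.

\bibitem[AK26]{AK26}
B.~Achammer and P.~Kleinhenz.
Optimal decay for waves damped by superellipses.
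{\em arXiv:2606.06166}, 2026.

\bibitem[AL14]{AL14}
N.~Anantharaman and M.~L\'eautaud.
Sharp polynomial decay rates for the damped wave equation on the torus.
{\em Anal. PDE}, 7:159--214, 2014. With an appendix by S.~Nonnenmacher.

\bibitem[ALM16]{ALM16}
N.~Anantharaman, M.~L\'eautaud, and F.~Maci\`a.
Wigner measures and observability for the Schr\"odinger equation on the disk.
{\em Invent. Math.}, 206:485--599, 2016.

\bibitem[AM14]{AM14}
N.~Anantharaman and F.~Maci\`a.
Semiclassical measures for the Schr\"odinger equation on the torus.
{\em J. Eur. Math. Soc.}, 16:1253--1288, 2014.

\bibitem[BT10]{BT10}
A.~Borichev and Y.~Tomilov.
Optimal polynomial decay of functions and operator semigroups.
{\em Math. Ann.}, 347:455--478, 2010.

\bibitem[Bur98]{Bur98}
N.~Burq.
D\'ecroissance de l'\'energie locale de l'\'equation des ondes pour le probl\`eme ext\'erieur et absence de r\'esonance au voisinage du r\'eel.
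{\em Acta Math.}, 180:1--29, 1998.

\bibitem[BZ15]{BZ15}
N.~Burq and C.~Zuily.
Laplace eigenfunctions and damped wave equation on product manifolds.
{\em Appl. Math. Res. Express}, 2015(2):296--310, 2015.

\bibitem[Che73]{Che73}
P.~R. Chernoff.
Essential self-adjointness of powers of generators of hyperbolic equations.
{\em J. Funct. Anal.}, 12:401--414, 1973.

\bibitem[Cle88]{Cle88}
J.-L. Clerc.
Fonctions sph\'eriques des espaces sym\'etriques compacts.
{\em Trans. Amer. Math. Soc.}, 306:421--431, 1988.

\bibitem[DJN22]{DJN22}
S.~Dyatlov, L.~Jin, and S.~Nonnenmacher.
Control of eigenfunctions on surfaces of variable curvature.
{\em J. Amer. Math. Soc.}, 35:361--465, 2022.

\bibitem[DK20]{DK20}
K.~Datchev and P.~Kleinhenz.
Sharp polynomial decay rates for the damped wave equation with H\"older-like damping.
{\em Proc. Amer. Math. Soc.}, 148:3417--3425, 2020.

\bibitem[DKP25]{DKP25}
K.~Datchev, P.~Kleinhenz, and A.~Prouff.
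Geometry of wave damping on the torus.
{\em arXiv:2509.05239}, 2025.

\bibitem[Har89]{Har89}
A.~Haraux.
S\'eries lacunaires et contr\^ole semi-interne des vibrations d'une plaque rectangulaire.
{\em J. Math. Pures Appl.}, 68:457--465, 1989.

\bibitem[Hel78]{Hel78}
S.~Helgason.
{\em Differential Geometry, Lie Groups, and Symmetric Spaces}.
Academic Press, 1978.

\bibitem[Hel84]{Hel84}
S.~Helgason.
{\em Groups and Geometric Analysis}.
Academic Press, 1984.

\bibitem[Jaf90]{Jaf90}
S.~Jaffard.
Contr\^ole interne exact des vibrations d'une plaque rectangulaire.
{\em Port. Math.}, 47:423--429, 1990.

\bibitem[Kle19]{Kle19}
P.~Kleinhenz.
Decay rates for the damped wave equation with finite regularity damping.
{\em arXiv:1910.06372}, 2019.

\bibitem[Kle25]{Kle25}
P.~Kleinhenz.
Sharp energy decay rates for the damped wave equation on the torus via non-polynomial derivative bound conditions.
{\em arXiv:2502.09745}, 2025.

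\bibitem[Kom92]{Kom92}
V.~Komornik.
On the exact internal controllability of a Petrowsky system.
{\em J. Math. Pures Appl.}, 71:331--342, 1992.

\bibitem[Kos61]{Kos61}
B.~Kostant.
Lie algebra cohomology and the generalized Borel--Weil theorem.
{\em Ann. of Math.}, 74:329--387, 1961.

\bibitem[Leb92]{Leb92}
G.~Lebeau.
Contr\^ole de l'\'equation de Schr\"odinger.
{\em J. Math. Pures Appl.}, 71:267--291, 1992.

\bibitem[Leb96]{Leb96}
G.~Lebeau.
\'Equation des ondes amorties.
In {\em Algebraic and Geometric Methods in Mathematical Physics (Kaciveli, 1993)}, pages 73--109. Kluwer, 1996.

\bibitem[Mac08]{Mac08}
F.~Maci\`a.
Some remarks on quantum limits on Zoll manifolds.
{\em Comm. Partial Differential Equations}, 33:1137--1146, 2008.

\bibitem[Ral69]{Ral69}
J.~Ralston.
Solutions of the wave equation with localized energy.
{\em Comm. Pure Appl. Math.}, 22:807--823, 1969.

\bibitem[RT74]{RT74}
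J.~Rauch and M.~Taylor.
Exponential decay of solutions to hyperbolic equations in bounded domains.
{\em Indiana Univ. Math. J.}, 24:79--86, 1974.

\bibitem[Sim80]{Sim80}
B.~Simon.
The classical limit of quantum partition functions.
{\em Comm. Math. Phys.}, 71:247--276, 1980.

\bibitem[Sun23]{Sun23}
C.~Sun.
Sharp decay rate for the damped wave equation with convex-shaped damping.
{\em Int. Math. Res. Not.}, 2023. arXiv:2106.11782.

\bibitem[Zwo12]{Zwo12}
M.~Zworski.
{\em Semiclassical Analysis}.
American Mathematical Society, 2012.

\end{thebibliography}
\end{document}
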